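\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\newcommand{\BH}{\mathbf H}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BE}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Nt}{N_{\mathrm{th}}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} {\em #2}\par\smallskip
\noindent{\em Proof of Step #1:}}

\begin{document}

\title{Closed Minimal Surfaces in the Ends of Hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a geometrically infinite end of a hyperbolic $3$-manifold contains infinitely many closed embedded minimal surfaces, unless some finite volume hyperbolic $3$-manifold is fibered by minimal surfaces. For incompressible ends, the conclusion holds unconditionally for almost every ending lamination. Rank-$1$ cusps and unbounded geometry are allowed. We also determine the fundamental groups that force a geometrically finite manifold to contain a closed minimal surface.
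\end{abstract}

\maketitle

\section{Introduction}

Min-max theory produces a closed embedded minimal surface in every closed $3$-manifold \cite{Pi}. In a noncompact manifold the surfaces used in such a construction can drift away, and existence depends on the geometry at infinity. We study the following question from \cite{Co}.

\begin{question}\label{ques}
Which complete hyperbolic $3$-manifolds contain a closed embedded minimal surface?
\end{question}

All hyperbolic $3$-manifolds here are complete, connected and orientable. The letter $M$ always denotes one with finitely generated fundamental group.

For finite volume the answer is always positive \cite{Pi,CHMR,HW2}. In infinite volume, Coskunuzer \cite{Co} treated manifolds without rank-$1$ cusps, apart from geometrically infinite products (Type I) and handlebodies (Type II). The strongest later results we know are due to Coskunuzer, Huang, Lowe and Vargas Pallete \cite{CHLV}. They show that either every doubly degenerate manifold of a given genus with bounded geometry contains a closed minimal surface, or one such manifold is foliated by closed minimal surfaces. They construct Schottky manifolds that contain closed minimal surfaces. For many manifolds with rank-$1$ cusps, they find minimal surfaces of finite area, which need not be closed.

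A {\em minimal fibration} of a finite volume hyperbolic $3$-manifold is a fibration over the circle all of whose fibers are minimal. No example is known. The Hass--Thurston conjecture predicts that closed manifolds have none; see \cite{Ha,HW1,WW,CHLV}.

\begin{thm}\label{main}
Let $E\simeq S\times[0,\infty)$ be a geometrically infinite end of $M$, where $S$ may have boundary on rank-$1$ cusps. In each of the following cases, $M$ contains infinitely many pairwise disjoint, closed, embedded, stable minimal surfaces exiting $E$.
\begin{enumerate}
\item[(a)] There are Margulis tubes exiting $E$ whose core lengths tend to $0$ and whose boundaries have bounded area.
\item[(b)] $E$ is incompressible, and its ending lamination carries a measure outside a certain null subset of $\mathcal{PML}(S)$, which depends only on $S$.
\item[(c)] No finite volume hyperbolic $3$-manifold has a minimal fibration. If $S$ is closed and $E$ has bounded geometry, it is enough that no closed hyperbolic $3$-manifold has one.
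\end{enumerate}
\end{thm}

Part (b) settles Type I for almost every ending lamination. It does the same for punctured surface groups, a case singled out in \cite{Co}. Part (c) extends the alternative of \cite{CHLV} to every geometrically infinite end and gives infinitely many surfaces. It also replaces the foliated manifold of infinite volume by a fibered one of finite volume.

\begin{thm}\label{gf}
Let $M$ be geometrically finite, with cusps of any rank. If $\pi_1M$ is not a free product of abelian groups, then $M$ contains a closed embedded minimal surface, possibly one-sided.
\end{thm}

\begin{cor}\label{cor}
Suppose that no finite volume hyperbolic $3$-manifold has a minimal fibration. Then $M$ contains a closed embedded minimal surface, unless $M$ is geometrically finite and $\pi_1M$ is a free product of abelian groups.
\end{cor}

\noindent{\em Outline of the Proof:} We consider surfaces that cut across $E$ with almost the least possible area. If they cannot pass through certain balls, we use those balls as barriers and trap a closed minimal surface. In a cusped end, this surface consists of two sheets joined by arches in the cusps. Otherwise every geometric limit of $E$ is swept out by area minimizing surfaces. A rank-$2$ cusp prevents this, which gives (a) and (b). For (c), we pass to a limit in which the leaves have uniform geometry. Moving from leaf to leaf defines a flow on a compact space. We embed a minimal set of this flow in a smooth manifold of minimal surfaces and prove that it is hyperbolic. The closing lemma then yields a minimal fibration.

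Several ingredients have earlier sources. The alternative between gaps and foliations is modeled on Bangert's work on tori \cite{Ba}; compare also \cite{So}. That area minimizers avoid the tubes in (a) goes back to Hass and Thurston \cite{Ha}. This was developed in \cite{HW1,FV} and applied to quasi-Fuchsian manifolds in \cite{CHLV}. Analyticity is used for families of minimal surfaces in \cite{An,CHLV}. The hyperbolicity statement is an aperiodic version of results of McMullen \cite{Mc} and Kapovich \cite{Ka}.

\medskip
\noindent{\em Exceptional Manifolds:} We do not prove the Hass--Thurston conjecture, so Corollary \ref{cor} remains conditional. Its hypothesis is partly necessary: a cusped minimal fibration would contradict its conclusion. The condition on $\pi_1M$ in Theorem \ref{gf} is optimal. Both facts are proved in Section \ref{final}.

Section \ref{prelim} contains the preliminary lemmas, and Section \ref{mainsec} the proofs of the two theorems.

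\section{Preliminaries}\label{prelim}

\subsection{Cusps and Margulis Tubes.}
Fix $\epsilon>0$ well below the Margulis constant. The thick part $\Nt=\{\mathrm{inj}\ge\epsilon\}$ of a hyperbolic $3$-manifold $N$ is connected. Its complement consists of tubes and cusps with disjoint collars. We write $v(X)=\mathrm{vol}(X\cap\Nt)$. Geometric limits are always based in the thick part.

A rank-$1$ cusp has coordinates $(u,x,y)\in\BR/c_0\BZ\times\BR\times(1,\infty)$ and metric $(du^2+dx^2+dy^2)/y^2$. In cusps of either rank we call $y$ the {\em height}. Points outside the cusps count as lying below every height. The {\em walls} $\{x=\mathrm{const}\}$ are totally geodesic. The part of a wall above height $Y$ has area $c_0/Y$. A horospherical strip at height $Y$ and of width $D$ in $x$ has area $c_0D/Y^2$.

\begin{lem}\label{cap}
The sublevel sets of $G=y^2+3x^2$ have strictly mean convex boundary in the region $3|x|<y$.
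\end{lem}

\begin{proof}
On a plane tangent to a level set, the hyperbolic Hessian of $G$ is the Euclidean Hessian minus $G_y/y=2$ times the Euclidean metric. Let $\alpha$ be the angle of this plane with the horizontal. The Euclidean trace is $6\cos^2\alpha+2\sin^2\alpha-4=2\cos2\alpha$, and $|\tan\alpha|=3|x|/y$.
\end{proof}

\subsection{Area Minimizing Boundaries.}
A {\em minimizer} is a set $U\subset N$ of finite perimeter $P(U)$ such that $P(U)\le P(U')$ whenever $U\triangle U'$ is relatively compact. We use the following standard facts \cite{Gi,Sc}.

\begin{enumerate}
\item[(M1)] $\partial U$ is a smooth, properly embedded, stable minimal surface, with a universal bound on its second fundamental form $\II$. Along a geometrically convergent sequence, minimizers of bounded perimeter subconverge to a minimizer. Their boundaries converge smoothly on compact sets, with multiplicity one.
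\item[(M2)] A minimal surface through a point of injectivity radius at least $r$ has area at least $\pi r^2$ in the $r$-ball about that point. Put $\theta=\pi\epsilon^2$. In particular $\partial U\cap\Nt$ is covered by at most $CP(U)$ unit balls.
\item[(M3)] On a minimal surface, $\Delta\log y\le-1$ in a cusp, and $\Delta\cosh r\ge1$ in a tube, where $r$ is the distance to the core. Hence every component of a properly embedded minimal surface of finite area meets $\Nt$ (in a cusp, integrate the first inequality). Also, each of its points in $\Nt$ is a limit of its points in the interior of $\Nt$.
\end{enumerate}

\begin{lem}\label{cusp}
Let $U$ be a minimizer in $N$.
\begin{enumerate}
\item In each rank-$2$ cusp, $\partial U$ stays below a height independent of $U$.
\item Suppose that in a rank-$1$ cusp $\partial U\cap\{y=1\}\subset\{|x-x_0|\le R\}$. Then $\partial U\cap\{y\ge1\}\subset\{|x-x_0|\le R\}$. Above a height depending only on $R$, the surface $\partial U$ is empty or is a single graph over a wall. Such a graph approaches the wall smoothly, at a rate depending only on $R$.
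\item If $U'$ is a minimizer and $v(U\triangle U')<\infty$, then $P(U)=P(U')$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $T_s=\{\log y=s\}$, let $p(s)$ be the area of $\partial U$ above $T_s$, and let $m(s)$ be the smaller of the areas of $T_s\cap U$ and $T_s\setminus U$. Filling or emptying the cusp above $T_s$ shows that $p\le m$. This comparison is allowed because the areas of the tori tend to zero. The tori are homothetic, so $\mathrm{length}(\partial U\cap T_s)\ge\kappa\sqrt{m(s)}$ with $\kappa>0$ fixed. By the coarea formula, $-p'\ge\kappa\sqrt p$. Thus $p(s)=0$ for $s\ge2\kappa^{-1}\mathrm{area}(T_0)^{1/2}$.

(2) Let $d$ be the signed distance to the wall $\{x=x_0+R\}$. On $\partial U$ we have $\Delta d=(2-|\nabla d|^2)\tanh d$, and $d\le0$ at height $1$. Multiply by $\min(d^+,1)$ and integrate over $\partial U\cap\{y\ge1\}$, using cutoffs whose gradients tend to zero. Since the area is finite, we get $d\le0$. The other side is the same.

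So at height $y$ the surface is within $R/y$ of a wall. By the curvature bound and elliptic estimates, above a height depending on $R$ it is locally a graph of small gradient. It therefore covers the wall finitely many times. The sheets are ordered by $x$, so each is a graph. If there were two, we could delete two adjacent ones above height $Y$ and join them by a horospherical strip. This saves at least $2c_0/Y$ and costs at most $2Rc_0/Y^2$, which is impossible for large $Y$.

(3) Both boundaries meet $\Nt$ in compact sets, so $(U\triangle U')\cap\Nt$ is bounded. By (M3) and (2), $U\triangle U'$ lies in the union of a compact set, finitely many rank-$2$ cusps, and finitely many regions $\{|x|\le R\}$ of rank-$1$ cusps. Replacing $U$ by $U'$ below height $Y$ creates horospherical area $O(Y^{-2})$. Letting $Y\to\infty$ gives $P(U)\le P(U')$, and we conclude by symmetry.
\end{proof}

We say that $U$ {\em crosses} a rank-$1$ cusp if the graph in (2) is present. Equivalently, $U$ contains exactly one of the two ends $x\to\pm\infty$ of the horosphere. So minimizers with $v(U\triangle U')<\infty$ cross the same cusps. Each crossing contributes at least $c_0$ to $P(U)$.

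A {\em sweepout} of $N$ is an increasing family of minimizers, continuous in $L^1_{\mathrm{loc}}$, going from $\emptyset$ to $N$, whose {\em width} $\sup P$ is finite. By (M1), the boundaries in a sweepout cover $N$. Lemma \ref{cusp}(1) therefore gives:
\begin{equation}\label{norank2}
\text{a manifold with a sweepout has no rank-$2$ cusp.}
\end{equation}

\subsection{Geometrically Infinite Ends.}
By tameness \cite{Ag,CG}, each end of the complement of the cusps in $M$ has a neighborhood $E\simeq S\times[0,\infty)$, with $\partial S\times[0,\infty)$ on rank-$1$ cusps. Let $W$ be the union of $E$ and the vertical rays above $\partial S\times[0,\infty)$. We choose the projection $h:W\to[0,\infty)$ to equal $\pm x+\mathrm{const}$ in and near the cusps. Let $W_Y$ be the part of $W$ of height at most $Y$. The sets $W_Y\cap\{c\le h\le c'\}$ are compact and connected.

A sequence of sets {\em exits} $E$ if it lies in $W$ and the minimum of $h$ tends to infinity. A {\em limit of $E$} is a geometric limit of $M$ with base points exiting $E$. A limit of limits of $E$ is again a limit of $E$.

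A {\em cut} is a set $U$ with $\{h<a\}\subset U\subset\{h<b\}$ for some $0<a<b$, and of finite perimeter in $\{h>0\}$. Put
\[
A(a)=\inf\{P(U):U\supset\{h<a\}\text{ is a cut}\},\qquad A=\lim_{a\to\infty}A(a).
\]
The function $A(a)$ is nondecreasing. If $E$ is geometrically infinite, then $A<\infty$. Indeed, $E$ has an exiting sequence of simplicial hyperbolic surfaces of area at most $2\pi|\chi(S)|$, properly homotopic in the end to a level surface \cite{Bo,Ca1}. Truncate them along horospheres on which they have bounded length, and extend them vertically. The sets they bound mod $2$ are cuts of bounded perimeter.

For $Y\geq 10$, let $r(Y)\le\epsilon$ be a lower bound for the injectivity radius at thick points and at points of rank-$1$ cusps of height at most $Y$. Put $\theta(Y)=\pi r(Y)^2$.

\begin{lem}\label{slab}
Fix $Y\ge10$.
\begin{enumerate}
\item For large $c\le c'$ there are $c^-<c$ and $c^+>c'$, with $c^-\to\infty$ as $c\to\infty$, such that the following holds. A minimal surface properly embedded in $\{c^-<h<c^+\}$ that meets $W_Y\cap\{c\le h\le c'\}$ has area at least $\theta(Y)$.
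\item For every $a$ there is an interval $I=(a,b)$, called a {\em buffer}, such that every minimal surface of area at most $2A+1$ properly embedded in $\{h\in I\}$ misses $W_Y\cap\{h=c\}$ for some $c\in I$.
\end{enumerate}
\end{lem}

\begin{proof}
Add to $W_Y\cap\{c\le h\le c'\}$ the finitely many tubes that meet it. Choose $c^\pm$ so that the open slab contains the $1$-neighborhood of this compact set. No component of the surface lies in a tube, so the surface contains a point of this set with injectivity radius at least $r(Y)$. Now (M2) gives (1). For (2), let $I$ contain more than $(2A+1)/\theta(Y)$ disjoint intervals $(c^-,c^+)$.
\end{proof}

\subsection{Rigidity and Closing Lemmas.}
Let $\BE\to N$ be the flat bundle of local Killing fields, with its standard metric.

\begin{lem}[\cite{MM}, {\cite[\S1]{HK}}]\label{weitz}
There is a constant $C$ such that $\|\eta\|\le C(\|d\eta\|+\|d^*\eta\|)$ for every $\BE$-valued $1$-form $\eta$ with $\eta,d\eta,d^*\eta\in L^2(N)$.
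\end{lem}

This is the Weitzenb\"ock inequality for compactly supported forms, extended by completeness of $N$.

\begin{lem}\label{closing}
Let $\xi$ be a smooth nowhere zero vector field on a manifold $\V$, and let $\K$ be a compact minimal set of its flow. Suppose that the linearized flow on $(T\V/\BR\xi)|_\K$ has no nonzero bounded orbit. Then $\V$ contains a periodic orbit.
\end{lem}

Indeed, over a minimal base such a linear flow has an exponential dichotomy \cite{SS,Se}. So $\K$ is a hyperbolic set, and the Anosov closing lemma \cite{KH} applies to its recurrent orbits.

\section{The Main Results}\label{mainsec}

\subsection{Geometrically Infinite Ends.}
We prove Theorem \ref{main} in six steps. A set $U$ {\em bisects} $B$ if $\mathrm{vol}(U\cap B)=\frac12\mathrm{vol}(B)$. We say that $E$ has a {\em gap} if there are $\delta>0$, $a_0$, $Y_0\ge10$ and an exiting sequence of topological balls $B_n\subset W_{Y_0}$ with the following property: every cut that contains $\{h<a_0\}$ and bisects some $B_n$ has perimeter at least $A+\delta$.

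\step{1}{If $E$ has a gap, then a sequence of closed embedded stable minimal surfaces exits $E$.}
Put $\theta_0=\theta(Y_0)$ and $\eta=\min(\delta,\theta_0,1)/100$. Choose $Y\ge Y_0$ so that each level of $h$ has area less than $\eta$ above height $Y$. Take any $a\ge a_0$ with $A(a)>A-\eta$. We will find a closed minimal surface in $\{h\ge a\}$.

Choose the following objects, in disjoint slabs and in order of increasing $h$:
\[
a,\ I_1,\ B^1,\ \partial V_1,\ B^2,\ I_2,\ [m,m'],\ I_3,\ B^3,\ \partial V_2,\ B^4,\ I_4,\ b.
\]
The $I_i$ are buffers for the height $Y$, the $B^i$ are balls of the gap, and the $V_i$ are cuts with $P(V_i)<A+\eta$. We leave enough room that the interval $(c^-,c^+)$ of Lemma \ref{slab}(1), for the height $Y_0$ and the slab spanned by $B^1$ and $B^2$, lies between $I_1$ and $I_2$. We do the same for $B^3$ and $B^4$. The length $m'-m$ is large in terms of $A$ and $\eta$.

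Let $Q$ be the compact set obtained from $\{a\le h\le b\}$ by deleting $\{y^2+3h^2>R^2\}$ in the cusps. Take $R$ so large that the resulting caps lie above height $Y$, are mean convex by Lemma \ref{cap}, and have total area less than $\eta$. Put $K=E\cap\{m\le h\le m'\}$.

Let $\Omega$ have least perimeter among the sets with $K\subset\Omega\subset Q$ that fill at least half of $B^2$ and of $B^3$, and at most half of $B^1$ and of $B^4$. Comparison with $(V_2\setminus V_1)\cap Q$ gives $P(\Omega)<2A+3\eta$.

\smallskip
{\em The constraints on the balls are inactive.} For a vertical ray above $K$, let $y_*$ be the first height at which it leaves $\Omega$. Projection gives $\int y_*^{-2}\,du\,dx\le P(\Omega)$. For $m<c<m'$, the area of $\{h=c\}\setminus\Omega$ is at most $\int y_*^{-1}du$. By Cauchy--Schwarz, the mean of this over $c$ is $O((m'-m)^{-1/2})$. So we can choose a generic $c\in(m,m')$ for which it is less than $\eta$.

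The sets
\[
U^-=\{h<c\}\setminus\Omega,\qquad U^+=\{h<c\}\cup\Omega
\]
are cuts containing $\{h<a\}$, and $P(U^-)+P(U^+)<2A+5\eta$. Each has perimeter greater than $A-\eta$. Hence
\begin{equation}\label{budget}
P(U^\pm)<A+6\eta<A+\delta .
\end{equation}
By the gap property, $\Omega$ bisects none of the four balls.

In the cusps, $\partial Q$ consists of walls and caps. Intersecting a local competitor with $Q$ does not increase its perimeter there, by the divergence theorem applied to the unit normals of the walls and of the level sets in Lemma \ref{cap}. Thus $\Omega$ is locally minimizing, and $\partial\Omega$ is smooth and minimal, in the open set
\[
O=\{y>1\}\cup\bigl(\{a<h<b\}\setminus K\bigr).
\]

\smallskip
{\em One component of $\partial\Omega$ stays in $O$.} Choose generic $c_i\in I_i$ such that $\partial\Omega$ misses $W_Y\cap\{h=c_i\}$. Let $i=3$ or $4$. The set $U^+$ either contains this connected piece of the level or is disjoint from it. Accordingly, $U^+\cup\{h<c_i\}$ or $U^+\cap\{h<c_i\}$ is a cut whose boundary consists of the part of $\partial U^+$ on one side of the level, together with area less than $\eta$. By \eqref{budget}, the part of $\partial U^+$ on the other side has area less than $8\eta$.

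On the other hand, $\Omega$ fills more than half of $B^3$ and less than half of $B^4$. So $\partial\Omega$ meets the part of $W_{Y_0}$ spanned by these balls, and has area at least $\theta_0>8\eta$ in $\{c_3<h<c_4\}$. The small sides are therefore $\{h<c_3\}$ and $\{h>c_4\}$. The same argument applies to $U^-$. Hence $\partial\Omega$ has area less than $32\eta<\theta_0$ outside the two {\em windows} $\{c_1\le h\le c_2\}$ and $\{c_3\le h\le c_4\}$.

It follows that $\partial\Omega$ has no point of height $3$ outside the windows. Indeed, the component of $\partial\Omega$ in the $r(Y_0)$-ball about such a point cannot cross a level $c_i$, and has area at least $\theta_0$ by (M2).

Let $\Sigma$ be a component of $\partial\Omega\cap O$ that meets a window. A path in $\Sigma$ can leave a window only above height $Y$, and it then stays above height $3$ until it enters a window again. So $\Sigma$ lies in a compact subset of $O$, and is a closed embedded minimal surface. It is stable because small variations are admissible after intersecting with $Q$. Since $a$ was arbitrarily large, Step 1 follows. \hfill$\Box$

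\step{2}{If $E$ has no gap, then every limit $N$ of $E$ has a sweepout of width at most $A$.}
Call a sequence of cuts $U_n$ {\em optimal} if $P(U_n)\to A$ and $U_n\supset\{h<a_n\}$ with $a_n\to\infty$. Any $L^1_{\mathrm{loc}}$ limit in $N$ of an optimal sequence is a minimizer of perimeter at most $A$. Otherwise a compactly supported improvement could be transplanted to $U_n$, contradicting $A(a)\to A$. Intersections and unions of optimal sequences are optimal, because
\[
P(U\cap V)+P(U\cup V)\le P(U)+P(V).
\]

Fix a countable basis of balls in $N$. Each of them corresponds to an exiting sequence of balls of bounded height in $M$. As there is no gap, some optimal sequence bisects these balls. Pass to a diagonal subsequence, and take the closure in $L^1_{\mathrm{loc}}$ of the lattice generated by the limits, $\emptyset$ and $N$. We obtain a compact family $\mathcal U$ of minimizers of perimeter at most $A$. It is closed under intersection and union, and every basis ball is bisected by one of its members.

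Take a maximal chain in $\mathcal U$; it is compact. If $U\subsetneq U'$ are in the chain, then $U'\setminus U$ contains a basis ball. If $V\in\mathcal U$ bisects that ball, then $(U\cup V)\cap U'$ lies strictly between $U$ and $U'$. So the chain has no jumps. Parametrized by a finite measure with positive density, it is a sweepout. \hfill$\Box$

\step{3}{Cases (a) and (b) of Theorem \ref{main} hold.}
In case (a), the boundary tori have bounded diameter and the radii of the tubes tend to infinity. A limit based on these tori has a rank-$2$ cusp. By \eqref{norank2} and Step 2, $E$ has a gap, and Step 1 applies.

We reduce (b) to (a). Pass to the cover corresponding to $\pi_1S$, with holonomy $\rho$. We use the ergodicity of the Teichm\"uller flow \cite{Ma} and Fubini's theorem. They show that almost every $[\nu]\in\mathcal{PML}(S)$ is filling and uniquely ergodic, and is the vertical lamination of a unit area quadratic differential whose forward orbit is dense in moduli space. Let $\lambda$ be its horizontal lamination, and suppose that $\nu$ is supported on the ending lamination of $E$.

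Let $\psi$ be any pseudo-Anosov class, with invariant measured laminations $\mu^\pm$ of intersection number $1$. By density there are mapping classes $g_n$ and times $t_n\to\infty$ with
\[
g_n(e^{t_n}\nu)\to\mu^+,\qquad g_n(e^{-t_n}\lambda)\to\mu^- .
\]
In $\rho_n=\rho\circ g_n^{-1}$ these laminations have lengths $0$ and $O(e^{-t_n})$.

Thurston's double limit theorem \cite[\S6]{Th2} says that Kleinian surface groups subconverge algebraically if two sequences of laminations, whose limits jointly fill $S$, have bounded lengths in them. So $\rho_n$ subconverges. By continuity of length \cite{Br}, $\mu^\pm$ have length zero in the limit, and so they are its ending laminations. By the ending lamination theorem \cite{BCM}, the limit is the infinite cyclic cover $N_\psi$ of the mapping torus of $\psi$. This limit is doubly degenerate without accidental parabolics, so the convergence is also geometric \cite[Ch.~9]{Th1}, \cite{Ca2}.

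For a fixed nonperipheral simple closed curve $\alpha$, the curves $g_n^{-1}\alpha$ have bounded $\rho$-length and converge projectively to $\nu$. Hence their geodesics exit $E$, and so do the base points. Thus every $N_\psi$ is a limit of $E$.

Now fix $\psi$ and place $\alpha$ in a fiber of its mapping torus. The complement of $\alpha$ is hyperbolic, and the mapping tori of $T_\alpha^k\psi$ are Dehn fillings of it \cite{LM}. As $k\to\infty$, the filling tubes have core lengths tending to $0$ and boundaries of bounded area. They lift to the cyclic covers. A diagonal argument shows that $E$ satisfies (a). \hfill$\Box$

\medskip
It remains to construct a minimal fibration when $E$ has no gap. We assume this from now on.

\step{4}{Some limit $N$ of $E$ is a product $S'\times\BR$ foliated by minimal surfaces of uniform geometry. This means that the following hold with uniform constants. The leaves have bounded area and curvature. The closed geodesics of $N$ have lengths bounded below. In every cusp each leaf has bounded $x$-range, and is a single graph over a wall above a fixed height. Every limit of $N$ has such a foliation, obtained as a limit of this one.}
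Let $w_0\geq\theta$ be the infimum of the widths of all sweepouts of limits of $E$. Choose a sweepout $\{U_\tau\}$ of a limit $N$, of width $w<w_0+\theta/4$. Choose $\tau_0$ with $p=P(U_{\tau_0})>w-\theta/4$.

\smallskip
{\em Runs.} Let $J$ be the interval of those $\tau$ with $v(U_\tau\triangle U_{\tau_0})<\infty$. By Lemma \ref{cusp}(3), $P(U_\tau)=p$ on $J$. We claim that $J$ is open. Let $\tau\in J$, and let $\tau'$ be close to $\tau$. By lower semicontinuity, all but $\theta/2$ of the area of $\partial U_{\tau'}$ lies in a fixed compact set. By (M2), both boundaries meet $\Nt$ only in the interior of a fixed larger compact set. On the frontier of that set in $\Nt$, the sets $U_\tau$ and $U_{\tau'}$ agree by (M1). Since $\Nt$ is connected, they agree on the rest of $\Nt$. So $\tau'\in J$.

By monotone convergence, $v(U_\tau\triangle U_{\tau_0})\to\infty$ at both ends of $J$. Minimizers that agree on $\Nt$ are equal, by (M3) and unique continuation. We can therefore reparametrize to obtain a {\em run}: an increasing continuous family of minimizers $U_t$, $t\in\BR$, with $v(U_t\setminus U_s)=t-s$ for $s<t$. Write $\Gamma_t=\partial U_t\cap\Nt$.

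For every $T$ there is $R(T)$ such that
\begin{equation}\label{displ}
|t-s|\le T\quad\Longrightarrow\quad\Gamma_t\text{ lies in the $R(T)$-neighborhood of }\Gamma_s .
\end{equation}
Otherwise, take a limit based at points of $\Gamma_t$ that are farther and farther from $\Gamma_s$. By (M3), the limit of $U_s$ has empty boundary. The limit of $U_t$ has nonempty boundary and differs from it by thick volume at most $T$. This contradicts Lemma \ref{cusp}(3).

\smallskip
{\em The diameter of $\Gamma_t$ is bounded.} Suppose that it tends to infinity at times $t_n$. By \eqref{displ} it does so uniformly on intervals $[s_n,s_n']$ whose lengths tend to infinity. By (M2), for each $R$ the $R$-neighborhoods of $\Gamma_{s_n}$ and $\Gamma_{s_n'}$ have bounded volume. So there are thick points $q_n\in U_{s_n'}\setminus U_{s_n}$ whose distance from both of these sets tends to infinity.

In a limit based at $q_n$, the sets $U_{s_n}$ converge to $\emptyset$ and the sets $U_{s'_n}$ to the whole manifold. The intermediate sets subconverge to a sweepout. Each of them has a thick boundary point far from $q_n$. By (M2), this sweepout has width at most $p-\theta<w_0$, a contradiction.

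Call a run {\em bounded} if $\sup_t\mathrm{diam}\,\Gamma_t<\infty$. In a bounded run, the thick parts of $U_{t+1}\setminus U_t$ have volume $1$ and lie at bounded distance from $\Gamma_t$. This has two consequences. First, $\Gamma_t$ leaves every compact set as $t\to\pm\infty$, so a bounded run is a sweepout. Second, for any times $t_n$, the runs $U_{t_n+t}$ based on $\Gamma_{t_n}$ subconverge to a bounded run. We call this a limit of the run. By \eqref{norank2}, none of these manifolds has a rank-$2$ cusp.

\smallskip
{\em Maximal runs.} All members of a run cross the same cusps, and there are at most $p/c_0$ of them. Each crossed cusp gives a crossed cusp in any limit of a bounded run. Indeed, by (M2) the intersection of $\partial U_{t_n}$ with the horosphere $\{y=1\}$ splits into boundedly many bounded clusters that move apart along the horosphere. Across one of the clusters, the horosphere passes from $U_{t_n}$ to its complement. Different clusters, and different cusps or tubes, give different cusps in the limit.

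Among the limits of our run, choose one that crosses the largest number $k$ of cusps, and call its manifold $N$. All of its limits also cross exactly $k$ cusps.

Suppose that $N$ has an uncrossed cusp, or arbitrarily short geodesics. Since the run is a sweepout, there are times $t_n$ at which $\partial U_{t_n}$ goes arbitrarily deep into thin components other than the $k$ crossed cusps. By (M3), these deep points are joined in $\partial U_{t_n}$ to $\Gamma_{t_n}$. By (M2), such a path stays at bounded distance from $\Gamma_{t_n}$ until it first reaches any given depth. So a limit has an additional cusp in which the boundary has unbounded height. By Lemma \ref{cusp}(2) that cusp is crossed, contradicting the choice of $k$.

Thus $N$ has a lower bound on the lengths of closed geodesics, and has exactly $k$ cusps. The same holds for its limits. Moreover, $\partial U_t\cap\{y=1\}$ has uniformly bounded $x$-range in each cusp. Otherwise there would be two clusters, and a limit would have more than $k$ cusps. Lemma \ref{cusp}(2) now gives the uniform description of $\partial U_t$ in the cusps.

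Call the components of the surfaces $\partial U_t$ {\em leaves}. They cover $N$. Since the $U_t$ are nested, any two leaves are equal or disjoint by the maximum principle. Each leaf consists of a part of bounded diameter and of ends that approach walls uniformly. So if $q_n\to q$, the leaf through $q_n$ is eventually a normal graph over the leaf through $q$, of a function tending to zero uniformly with all derivatives. The leaves are therefore the fibers of a fibration of $N$ over a $1$-manifold. As $\Nt$ is unbounded, the base is $\BR$. The same reasoning applies to every limit of the run. \hfill$\Box$

\medskip
Consider all leaves of these limits, each with its coorientation and a basis of $H_1(S';\BZ/3)$. Identify two of them if they are congruent, that is, if an orientation preserving diffeomorphism matches their first and second fundamental forms and their bases. By Step 4 this space is compact. It carries a flow, in which a leaf moves through its foliation and sweeps out volume at unit rate. Let $\K$ be a minimal set of this flow.

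\step{5}{The flow on $\K$ extends to a smooth nonsingular local flow on a manifold $\V\supset\K$ of equivariant minimal surfaces. Along each orbit the holonomy is constant and the normal velocity is positive.}
Let $\X$ be the variety of characters $\pi_1S'\to\mathrm{PSL}_2\mathbb C$ that are parabolic on the peripheral subgroups. Near a discrete faithful $\rho$ it is a complex manifold. Its tangent space is the space $H^1_{\rm par}$ of classes in $H^1(\pi_1S',\mathrm{Ad}\,\rho)$ that vanish on the peripheral subgroups.

Fix $L\in\K$, with holonomy $\rho$ and lift $F:\widetilde{S'}\to\BH^3$. H\"older norms on $L$ are taken uniformly over unit balls of its universal cover.

\smallskip
{\em The Jacobi operator.} The operator $\Delta-2:C^{2,\alpha}\to C^{\alpha}$ is invertible, and $\II$ decays in the ends. So $\mathcal J=\Delta-2+|\II|^2$ is Fredholm of index $0$. Outside a compact part of $L$ we have $|\II|^2<1$, and there the maximum principle holds for bounded solutions.

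Write the neighboring leaves as graphs and divide by their suprema, which are attained in this compact part. In the limit we obtain a bounded Jacobi field $f>0$. If $f_1$ is another bounded Jacobi field, the maximum principle in the ends shows that $|f_1|/f$ attains its supremum. So $f_1/f$ is constant. Thus $\ker\mathcal J=\BR f$. Since $L$ has finite area, integration by parts shows that the range of $\mathcal J$ is $\{g:\int fg=0\}$.

\smallskip
{\em Charts.} For $\sigma\in\X$ near $\rho$, choose representations and $\sigma$-equivariant immersions $F_\sigma$ that depend analytically on $\sigma$, with $F_\rho=F$, and such that each end of $F_\sigma$ is congruent to that of $F$. To construct them, move each end by an isometry conjugating its $\rho$-parabolic to its $\sigma$-parabolic. Then patch with a partition of unity in the hyperboloid model.

Let $H(\sigma,\phi)$ be the mean curvature of the normal graph of $\phi$ over $F_\sigma$. This is an analytic map from a neighborhood of $(\rho,0)$ in $\X\times C^{2,\alpha}$ to $C^\alpha$. By the implicit function theorem, the system
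\[
H(\sigma,\phi)=\mu f,\qquad\int_L\phi f=s
\]
has a unique small solution $\phi(\sigma,s)$, $\mu(\sigma,s)\in\BR$, analytic in $(\sigma,s)$.

The zero set of $\mu$ parametrizes all equivariant minimal surfaces near $L$. We use these sets as charts for the space of congruence classes. Small charts are injective. Indeed, a congruence between two surfaces near $L$ is close to an isometry of $L$ that acts trivially on $H_1(S';\BZ/3)$, and such an isometry is the identity by Serre's lemma. Changes of chart are smooth and act on $\sigma$ by a mapping class.

Put $Z=\{\sigma:\mu(\sigma,\cdot)\equiv0\}$. If $L'\in\K$ is near $L$ and has holonomy $\sigma$, its neighboring leaves show that $\mu(\sigma,\cdot)$ vanishes on an interval. So $\sigma\in Z$ by analyticity.

For $\sigma\in Z$ near $\rho$, varying $s$ gives a family of minimal surfaces. Its normal velocity is a bounded Jacobi field, uniformly close to a positive multiple of $f$. It is positive on the compact part, and hence everywhere by the maximum principle.

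\smallskip
{\em The manifold $\V$.} Consider pairs consisting of a nonempty open set $\mathcal O\subset\K$ within a chart, and a real analytic submanifold $V\subset\X$ containing the holonomies of $\mathcal O$. Choose a pair with $\dim V$ least. We claim:

\begin{quote}
$(*)$ Let $z\in\mathcal O$. If an analytic function $g$ on $V$, defined near the holonomy of $z$, vanishes on the holonomies of a neighborhood of $z$, then its germ is zero.
\end{quote}

If not, let $j\ge1$ be the least order of a partial derivative of $g$ that is nonzero at one of these holonomies. Some derivative of order $j-1$ then vanishes at all of them and has nonzero differential at one. Near that point its zero set is a smooth hypersurface of $V$, contradicting the choice of $V$.

Applying $(*)$ to the functions $\mu(\cdot,s)$ gives $V\subset Z$ near these holonomies. Also by $(*)$, the germ of $V$ is the smallest analytic germ containing the holonomies of a neighborhood of $z$. So it does not depend on any choice.

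The flow acts on $\K$ by homeomorphisms and changes the holonomy coordinates only by mapping classes, which are analytic automorphisms of $\X$. By minimality, the translates of $\mathcal O$ cover $\K$. We thus have compatible germs $V$ at all points of $\K$. The sets $V\times\{|s|<s_0\}$, suitably shrunk, fit together to form a manifold $\V\supset\K$. Let $\xi$ be the positive multiple of $\partial_s$ whose normal velocity has integral $1$. \hfill$\Box$

\step{6}{$\V$ contains a periodic orbit, and this orbit is a minimal fibration of a finite volume hyperbolic $3$-manifold.}
Let $N\simeq S'\times\BR$ be the manifold swept out by an orbit in $\K$, and let $t:N\to\BR$ be the flow time. Along the orbit, $T\V/\BR\xi$ is a subspace of $H^1_{\rm par}\subset H^1(N,\BE)$, and the linearized flow is the identity on cohomology. Fix a continuous norm on the bundle $H^1_{\rm par}$ over $\K$. By Lemma \ref{closing}, we must show that a class $\zeta$ whose norm is bounded over all leaves of $N$ is zero. The constants below are uniform because $\K$ is compact.

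Fix a large height $Y$. The gradient of $t$ is bounded below height $Y$, and the leaves have bounded $x$-range in the cusps. So there is a smooth function $\tau$ with $|\tau-t|\le C_1$ and with bounded gradient below height $Y$, which above that height is a function of $x$ with bounded derivative. The sets $\{|\tau-j|\le1\}$ have bounded volume.

The class $\zeta$ defines a flat affine bundle modeled on $\BE$, which has a parallel section exactly when $\zeta=0$. Since $\zeta$ is bounded and vanishes on the cusps, this bundle has sections $e_j$ over $\{|t-j|\le C_1+3\}$ with $|\nabla e_j|\le C$ that are parallel above height $Y$.

The difference $e_j-e_{j+1}$ is a section of $\BE$ with bounded derivative. As $\BE$ has no nonzero parallel section over a leaf, this difference is bounded below height $Y$. Above that height it is parallel. It is therefore a complex multiple of the parabolic Killing field, and has norm $O(1/y)$.

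Take a partition of unity $\chi(\tau-j)$ with $\chi$ supported in $(-1,1)$, and put
\[
\omega=\nabla\Bigl(\sum_j\chi(\tau-j)\,e_j\Bigr).
\]
This closed $\BE$-valued form represents $\zeta$. It is bounded, since $|d\tau|=O(y)$ in the cusps. Above height $Y$ it is a multiple of $dx$, so $d\tau\wedge\omega=0$ there.

Let $\beta$ be a compactly supported cutoff equal to $1$ near $0$, and put $\omega_R=\beta(\tau/R)\,\omega$. Then $\omega_R\in L^2$, and
\[
\|d\omega_R\|^2=R^{-2}\|\beta'(\tau/R)\,d\tau\wedge\omega\|^2\le C/R .
\]
Write $\omega_R=\alpha_R+\eta_R$, where $\alpha_R$ is an $L^2$ limit of exact forms and $d^*\eta_R=0$. Since $d\eta_R=d\omega_R$, Lemma \ref{weitz} gives $\|\eta_R\|\to0$. So on a compact core of $N$ the form $\omega$ is an $L^2$ limit of exact forms. Hence $\zeta=0$, and Lemma \ref{closing} gives a periodic orbit.

This orbit is a family $F_t:\widetilde{S'}\to\BH^3$, $t\in\BR$, of minimal immersions with a common holonomy and positive normal velocity. For some $T>0$, the surfaces $F_{t+T}$ and $F_t$ differ by a fixed isometry of $\BH^3$ and a reparametrization. The local diffeomorphism $(q,t)\mapsto F_t(q)$ is then the developing map of a hyperbolic structure on a mapping torus of $S'$. Its fibers are minimal and its volume is $T$.

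It remains to check completeness when $S'$ has punctures. Replace $T$ by a multiple so that the monodromy fixes each puncture. The holonomy of an end of the mapping torus is generated by a parabolic and an isometry commuting with it, so it preserves the height $y$. The ends of the surfaces $F_t$ stay at bounded distance from walls and go up the cusp, so $y$ is proper on this end. Since $\log y$ is $1$-Lipschitz, the structure is complete. \hfill$\Box$

\medskip
Under hypothesis (c), Steps 2, 4, 5 and 6 show that $E$ has a gap, and Step 1 gives the surfaces. If $S$ is closed and $E$ has bounded geometry, its limits have no cusps. Then $S'$ is closed, and so is the manifold of Step 6. In all three cases the surfaces are compact and exit $E$, so a subsequence is pairwise disjoint. Theorem \ref{main} follows. \hfill$\Box$

\subsection{Geometrically Finite Manifolds.}

\begin{proof}[Proof of Theorem \ref{gf}]
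By \cite{Pi,CHMR} we may assume that $M$ has infinite volume. Compress the boundary of a compact core as far as possible. This writes $\pi_1M$ as the free product of a free group and the groups of pieces with incompressible boundary. By hypothesis, some piece has nonabelian group. Its boundary cannot consist of tori, since then $M$ would have a cover of finite volume. So $M$ contains a closed, embedded, two-sided incompressible surface $S$ of genus at least $2$.

The cover $M_S$ corresponding to $\pi_1S$ has no rank-$2$ cusps. It is geometrically finite, by Thurston's theorem on finitely generated subgroups of geometrically finite groups of infinite covolume (see \cite{Ca2}). High in each cusp, its convex core is a slab $\{x_1\le x\le x_2\}$.

Let $C'$ be the $\frac14$-neighborhood of the convex core, smoothed in a compact set so that it remains convex. Since $\sinh\frac14<\frac13$, we have $3|x|<y$ on $C'$ above some height. For large $R$, delete $\{y^2+3x^2>R^2\}$ from $C'$ in each cusp, and call the result $D_R$. This is a compact deformation retract of $M_S$. By Lemma \ref{cap}, its boundary is piecewise smooth and mean convex. So the homotopy class of $S$ has a least area representative in $D_R$ \cite[\S6]{HS}.

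By Lemma \ref{cap} and the maximum principle, these representatives all lie in one fixed $D_{R_0}$. Nearest point projection to $C'$ does not increase area, and the $D_R$ exhaust $C'$. Hence they have least area in $M_S$, and project to least area maps into $M$.

Choose a compact core of $M$ containing the image of such a map in its interior. Enlarge the metric near the boundary of the core to make that boundary convex. The map still has least area, and it is homotopic to a two-sided incompressible embedding. By \cite[Theorem 5.1 and \S7]{FHS}, it is an embedding or a double cover of an embedded one-sided surface.
\end{proof}

Corollary \ref{cor} follows from Theorems \ref{main}(c) and \ref{gf}.

\section{Final Remarks}\label{final}

\subsection{Exceptional Manifolds.}
We first show that the condition on the group in Theorem \ref{gf} is optimal.

\begin{prop}\label{sharp}
Every finite free product of copies of $\BZ$ and $\BZ^2$ is the fundamental group of a geometrically finite hyperbolic $3$-manifold with no closed minimal surface.
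\end{prop}

\begin{proof}
Realize the factors as loxodromic cyclic groups and rank-$2$ parabolic groups $G_i$. Choose round disks $D_i\subset\partial\BH^3$ such that every nontrivial element of $G_i$ maps the exterior of $D_i$ into $D_i$. Conjugate so that each $D_i$ is a very small disk at the center of a disk $D_i'$, where the $D_i'$ are fixed and disjoint. By Klein combination, the $G_i$ generate their free product. This group is geometrically finite, with limit set in $\bigcup D_i$.

Let $\Pi_i$ be the plane midway between the planes over $\partial D_i$ and $\partial D_i'$. Let $r$ be the distance to their common perpendicular. Let $s$ be the coordinate along it, with $\Pi_i=\{s=0\}$. In the region $|s|\le1$, the convex hull of the limit set lies in $\{r\le r_0\}$, where $r_0$ is as small as we like. There $r^2-s^2/2$ is strictly subharmonic on minimal surfaces. Indeed, on any $2$-plane the Hessian of $r^2$ has trace at least $2$, and that of $s^2/2$ has trace at most $1+O(r_0)$.

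The preimage of a closed minimal surface is properly immersed in the convex hull. On its part in $|s|\le1$, the function $r^2-s^2/2$ takes its maximum at $|s|=1$, where it is negative. So this preimage misses every $\Pi_i$ and all their translates.

The regions complementary to these planes have stabilizers that are trivial or conjugate to some $G_i$. Hence a component of the surface lifts to a closed minimal surface in $\BH^3$ or in $\BH^3/G_i$. The inequalities in (M3) rule this out.
\end{proof}

The group $\BZ^2*\BZ$ gives a manifold without rank-$1$ cusps that is of neither Type I nor Type II. So these cusped compression bodies must be added to the exceptions in \cite[Theorem 1.2]{Co}.

\begin{prop}\label{nec}
If a noncompact finite volume hyperbolic $3$-manifold has a minimal fibration, then the associated infinite cyclic cover is geometrically infinite and contains no closed minimal surface.
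\end{prop}

\begin{proof}
The cover has infinite volume and its limit set is the whole sphere, so it is geometrically infinite. On a closed minimal surface, the lifted fibration to $\BR$ would attain a maximum. By the strong maximum principle, the surface would then contain a component of a fiber. Such a component is not compact.
\end{proof}

\subsection{The Remaining Cases.}
One would like to know, without any hypothesis, that every geometrically infinite $M$ contains a closed embedded minimal surface. We have not proved this. By Theorem \ref{main}(c), it follows from the nonexistence of minimal fibrations in finite volume. By Proposition \ref{nec}, it implies their nonexistence in the cusped case. So a complete answer to Question \ref{ques} requires deciding whether cusped minimal fibrations exist.

The other remaining manifolds are geometrically finite, with fundamental group a free product of abelian groups. For them the answer depends on the geometry: Proposition \ref{sharp} gives Schottky manifolds with no closed minimal surface, and \cite{CHLV} gives Schottky manifolds with infinitely many.

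\begin{thebibliography}{CHMR}

\bibitem[Ag]{Ag} I. Agol, {\em Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem[An]{An} M. Anderson, {\em Complete minimal hypersurfaces in hyperbolic $n$-manifolds}, Comment. Math. Helv. {\bf 58} (1983).

\bibitem[Ba]{Ba} V. Bangert, {\em On minimal laminations of the torus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 6} (1989).

\bibitem[Bo]{Bo} F. Bonahon, {\em Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. {\bf 124} (1986).

\bibitem[Br]{Br} J. Brock, {\em Continuity of Thurston's length function}, Geom. Funct. Anal. {\bf 10} (2000).

\bibitem[BCM]{BCM} J. Brock, R. Canary and Y. Minsky, {\em The classification of Kleinian surface groups, II}, Ann. of Math. {\bf 176} (2012).

\bibitem[CG]{CG} D. Calegari and D. Gabai, {\em Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. {\bf 19} (2006).

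\bibitem[Ca1]{Ca1} R. Canary, {\em Ends of hyperbolic 3-manifolds}, J. Amer. Math. Soc. {\bf 6} (1993).

\bibitem[Ca2]{Ca2} R. Canary, {\em A covering theorem for hyperbolic 3-manifolds and its applications}, Topology {\bf 35} (1996).

\bibitem[CHMR]{CHMR} P. Collin, L. Hauswirth, L. Mazet and H. Rosenberg, {\em Minimal surfaces in finite volume noncompact hyperbolic 3-manifolds}, Trans. Amer. Math. Soc. {\bf 369} (2017); erratum, arXiv:1810.07562.

\bibitem[Co]{Co} B. Coskunuzer, {\em Minimal surfaces in hyperbolic 3-manifolds}, arXiv:1806.10549.

\bibitem[CHLV]{CHLV} B. Coskunuzer, Z. Huang, B. Lowe and F. Vargas Pallete, {\em Existence of minimal surfaces in infinite volume hyperbolic 3-manifolds}, arXiv:2502.13795.

\bibitem[FV]{FV} J. Farre and F. Vargas Pallete, {\em Minimal area surfaces and fibered hyperbolic 3-manifolds}, arXiv:2105.02631.

\bibitem[FHS]{FHS} M. Freedman, J. Hass and P. Scott, {\em Least area incompressible surfaces in 3-manifolds}, Invent. Math. {\bf 71} (1983).

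\bibitem[Gi]{Gi} E. Giusti, {\em Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.

\bibitem[Ha]{Ha} J. Hass, {\em Minimal and quasi-minimal fibrations of hyperbolic 3-manifolds}, arXiv:1512.04145.

\bibitem[HS]{HS} J. Hass and P. Scott, {\em The existence of least area surfaces in 3-manifolds}, Trans. Amer. Math. Soc. {\bf 310} (1988).

\bibitem[HK]{HK} C. Hodgson and S. Kerckhoff, {\em Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. {\bf 48} (1998).

\bibitem[HW1]{HW1} Z. Huang and B. Wang, {\em Complex length of short curves and minimal fibration in hyperbolic 3-manifolds fibering over the circle}, Proc. London Math. Soc. {\bf 118} (2019).

\bibitem[HW2]{HW2} Z. Huang and B. Wang, {\em Closed minimal surfaces in cusped hyperbolic three-manifolds}, Geom. Dedicata {\bf 189} (2017).

\bibitem[Ka]{Ka} M. Kapovich, {\em On the dynamics of pseudo-Anosov homeomorphisms on representation varieties of surface groups}, Ann. Acad. Sci. Fenn. Math. {\bf 23} (1998).

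\bibitem[KH]{KH} A. Katok and B. Hasselblatt, {\em Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.

\bibitem[LM]{LM} D. Long and H. Morton, {\em Hyperbolic 3-manifolds and surface automorphisms}, Topology {\bf 25} (1986).

\bibitem[Ma]{Ma} H. Masur, {\em Interval exchange transformations and measured foliations}, Ann. of Math. {\bf 115} (1982).

\bibitem[MM]{MM} Y. Matsushima and S. Murakami, {\em On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds}, Ann. of Math. {\bf 78} (1963).

\bibitem[Mc]{Mc} C. McMullen, {\em Renormalization and 3-manifolds which fiber over the circle}, Princeton Univ. Press, 1996.

\bibitem[Pi]{Pi} J. Pitts, {\em Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton Univ. Press, 1981.

\bibitem[SS]{SS} R. Sacker and G. Sell, {\em Existence of dichotomies and invariant splittings for linear differential systems I}, J. Differential Equations {\bf 15} (1974).

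\bibitem[Sc]{Sc} R. Schoen, {\em Estimates for stable minimal surfaces in three-dimensional manifolds}, Ann. of Math. Stud. {\bf 103} (1983).

\bibitem[Se]{Se} J. Selgrade, {\em Isolated invariant sets for flows on vector bundles}, Trans. Amer. Math. Soc. {\bf 203} (1975).

\bibitem[So]{So} A. Song, {\em A dichotomy for minimal hypersurfaces in manifolds thick at infinity}, arXiv:1902.06767.

\bibitem[Th1]{Th1} W. Thurston, {\em The geometry and topology of 3-manifolds}, Princeton lecture notes.

\bibitem[Th2]{Th2} W. Thurston, {\em Hyperbolic structures on 3-manifolds, II}, arXiv:math/9801045.

\bibitem[WW]{WW} M. Wolf and Y. Wu, {\em Non-existence of geometric minimal foliations in hyperbolic three-manifolds}, arXiv:1901.02983.

\end{thebibliography}
\end{document}
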